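\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}
\title{Unconditional uniqueness for the critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that weak solutions of the defocusing quintic wave equation in 3D are unique in $L^\infty_t(\dot H^1)\cap\dot W^{1,\infty}_t(L^2)$. No energy inequality, continuity in time or space-time integrability is assumed. The result holds on $\R^3$ and on bounded domains, and it has a local version and a version in every higher dimension. For the focusing equation on $\R^3$, uniqueness holds if the energy increases by less than the energy of the ground state, and this threshold is optimal.
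\end{abstract}

\section{Introduction and statement of results}

This paper concerns real solutions of the energy-critical wave equation
\begin{equation}\label{eq:nlw}
\Box u+\mu u^5=0\quad\text{in }I\times\Omega,\qquad (u,\partial_tu)|_{t=0}=\phi .
\end{equation}
Here $\Box=\partial_t^2-\Delta$, and $\mu=1$ (defocusing) or $\mu=-1$ (focusing). The set $\Omega$ is either $\R^3$ or a smooth bounded domain of $\R^3$, with the Dirichlet condition. The data belong to the energy space $\HH=\dot H^1_0(\Omega)\times L^2(\Omega)$.

In the defocusing case, global weak solutions were obtained by Segal \cite{Se} and global smooth ones by Grillakis \cite{Gr}. For all $\phi\in\HH$, Shatah and Struwe \cite{SS94,SS98} constructed a global solution on $\R^3$, which is unique under an auxiliary Strichartz condition. Burq, Lebeau and Planchon \cite{BLP} did the same on bounded domains.

Whether the auxiliary condition can be dropped is the problem of unconditional uniqueness. The answer is positive for subcritical powers \cite{GV85}. For the critical power in dimension $d\ge4$, it is positive among solutions which are continuous in $\HH$, by Planchon \cite{Pl} and Bulut, Czubak, Li, Pavlovi\'c and Zhang \cite{B+}. In 3D the endpoint Strichartz estimate fails, and only conditional results were available. Struwe \cite{St} assumes the energy inequality and some space-time integrability. Masmoudi and Planchon \cite{MP}, whose theorem is our starting point, assume a local energy inequality on backward light cones and a bound for the flux through forward cones. The unconditional statement is listed as open, even for continuous solutions, in \cite{B+} and recently in \cite{CC,LMS}. For the defocusing energy-critical Schr\"odinger equation, uniqueness in $L^\infty_t(H^1)$ has just been proved by Chen, Holmer and Shen \cite{CHS}.

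We show that no additional condition is needed for (\ref{eq:nlw}) when $\mu=1$, and we find the optimal energy condition when $\mu=-1$.

\subsection{Weak and strong solutions}

Let $I$ be an interval. A \emph{weak solution} is a function $u\in L^5_{\loc}(I\times\Omega)$ which satisfies $\Box u+\mu u^5=0$ in the sense of distributions in the interior of $I\times\Omega$. For $\varphi\in C_0^\infty(\Omega)$, the function $t\mapsto\int u\varphi\,dx$ has its second derivative in $L^1_{\loc}(I)$. Thus $\vec u(t)=(u(t),\partial_tu(t))$ is defined at every $t\in I$ as a pair of distributions, and is continuous in that topology. This gives a meaning to the initial condition. We say that a weak solution
\begin{itemize}
\item has \emph{finite energy} if $\vec u(t)\in\HH$ for all $t\in I$ outside a countable set;
\item is \emph{bounded} if $\vec u\in L^\infty(I;\HH)$;
\item is \emph{strong} if $\vec u\in C(I;\HH)$ and $u\in L^5_{\loc}(I;L^{10}(\Omega))$.
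\end{itemize}
Closed balls of $\HH$ are weakly compact, hence closed for convergence of distributions. A bounded solution therefore satisfies its bound at every time and is weakly continuous in $\HH$. In particular it has finite energy. The energy of $\psi=(\psi_0,\psi_1)\in\HH$ is
$$
E(\psi)=\frac12\|\psi\|_\HH^2+\frac\mu6\|\psi_0\|_6^6,\qquad
\|\psi\|_\HH^2=\|\nabla\psi_0\|_2^2+\|\psi_1\|_2^2 .
$$

\subsection{The main results}

\begin{theorem}\label{th1}
Let $\mu=1$. Every weak solution of finite energy is strong. Consequently, for each $\phi\in\HH$ and each interval $I\ni0$, problem (\ref{eq:nlw}) has exactly one weak solution of finite energy. In particular, uniqueness holds in $L^\infty(I;\dot H^1_0)\cap\dot W^{1,\infty}(I;L^2)$.
\end{theorem}

Strong solutions conserve the energy and satisfy the local energy identity. So the two conditions imposed in \cite{MP} hold for every solution in the class considered there. Note also that no uniform bound on the energy is required.

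The focusing equation behaves differently. Let $W=(1+|x|^2/3)^{-1/2}$ be its ground state on $\R^3$.

\begin{theorem}\label{th2}
Let $\mu=-1$.
\begin{itemize}
\item[(a)] Every weak solution with $\vec u\in C(I;\HH)$ is strong. Hence uniqueness holds in this class.
\item[(b)] Let $\Omega=\R^3$. Let $v$ be a strong solution and $u$ a bounded weak solution on $[0,T]$, both with data $\phi$. If
\begin{equation}\label{eq:thr}
\operatorname*{ess\,sup}_{0<t<T}E(\vec u(t))<E(\phi)+E(W,0),
\end{equation}
then $u=v$.
\item[(c)] There exist $\phi$, $T$, $u$, $v$ as in (b), except that $E(\vec u(t))=E(\phi)+E(W,0)$ for $0<t\le T$, and $u\neq v$.
\end{itemize}
\end{theorem}

Part (c) is a direct consequence of the blow-up solutions of Krieger, Schlag and Tataru \cite{KST}. We include it because it shows that (b) is sharp.

The defocusing result is local in nature, and it is not restricted to 3D.

\begin{theorem}\label{th3}
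Let $O\subset\R\times\R^3$ be open, and let $u$ solve $\Box u+u^5=0$ in $\mathcal D'(O)$. Assume that $\vec u\in L^\infty(J;H^1(B)\times L^2(B))$ for all intervals $J$ and balls $B$ with $J\times B\Subset O$. Then $u\in L^5(J;L^{10}(B))$ for all such $J$ and $B$. Moreover, solutions in $L^\infty((0,T);H^1_{\loc}\times L^2_{\loc}(\R^3))$ are determined by their data.
\end{theorem}

\begin{theorem}\label{th4}
Let $d\ge4$ and $p=\frac{d+2}{d-2}$. Let $u\in L^p_{\loc}(I\times\R^d)$ solve $\Box u+|u|^{p-1}u=0$ in the sense of distributions, with $\vec u(t)\in\dot H^1\times L^2$ outside a countable set of times. Then $u$ is the restriction of a global Shatah--Struwe solution.
\end{theorem}

We make no claim about solutions whose energy is infinite at uncountably many times.

The proof of Theorem \ref{th1} has two steps. First we show that a weak solution which stays close to a fixed element of $\HH$ belongs to $L^5_t(L^{10}_x)$. For this we estimate all its regularizations simultaneously, at frequency $N$ on time intervals of length $L/N$, and we argue by induction on $L$. Frequency-dependent time intervals are a familiar tool \cite{BC,BGT}, and the induction is akin to Dodson's long-time Strichartz estimates \cite{Do}. The telescoping series which we use for the nonlinearity is due to Meyer \cite{Me}. Then Baire's theorem shows that a weak solution can fail to be strong only if some strong solution blows up. In \cite{CHS} the corresponding second step is carried out by starting from a time of almost maximal energy. The category argument applies to both signs and needs no bound on the energy.

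Section 2 collects the linear estimates. Theorem \ref{th1} is proved in Section 3, where a formal computation precedes the actual proof. Section 4 treats the focusing equation, and Section 5 contains the proofs of Theorems \ref{th3} and \ref{th4}.

\section{Linear estimates and strong solutions}

Constants $C$ may depend on $\Omega$. In this section $J$ is a compact interval of length at most $2$, and $s\in J$. We set $Z(J)=L^5(J;L^{10}(\Omega))$, $D=\sqrt{-\Delta}$, and
$$
U(t)\phi=\cos(tD)\phi_0+\frac{\sin(tD)}{D}\phi_1,\qquad
\II_sF(t)=\int_s^t\frac{\sin((t-t')D)}{D}F(t')\,dt'.
$$
The only dispersive estimate that we need in 3D is
\begin{equation}\label{eq:str}
\|U(\cdot)\phi\|_{Z(J)}\le C\|\phi\|_\HH ,
\end{equation}
for which see \cite{GV95} on $\R^3$ and \cite{BLP} on bounded domains. With Minkowski's inequality and the energy estimate, it gives
\begin{equation}\label{eq:duh}
\|\II_sF\|_{Z(J)}+\|(\II_sF,\partial_t\II_sF)\|_{C(J;\HH)}\le C\|F\|_{L^1(J;L^2)} .
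\end{equation}

For $N>0$ we regularize with the heat operator $S_N=e^{\Delta/N^2}$. It commutes with functions of $D$, is a contraction on each $L^q$, and tends strongly to the identity on $L^6$ and on $\HH$ as $N\to\infty$. Its kernel is dominated by the Gaussian. This fact, the Sobolev inequality and the spectral theorem give
\begin{equation}\label{eq:SN}
\|S_Ng\|_{10}\le CN^{1/5}\|\nabla g\|_2,\qquad
\|S_{2N}g-S_Ng\|_2\le CN^{-1}\|\nabla g\|_2 .
\end{equation}

\begin{lemma}\label{lem:lin}
We have $\|S_N\II_sF\|_{Z(J)}\le CN\|F\|_{L^{5/4}(J;L^{10/9})}$.
\end{lemma}

\begin{proof}
By (\ref{eq:str}), the operators $T_\pm g=e^{\pm itD}D^{-1}g$ are bounded from $L^2$ to $Z(J)$. Their adjoints are bounded from $L^{5/4}(J;L^{10/9})$ to $L^2$. The norm of $DS_N$ on $L^2$ is at most $N$. Hence
$$
T_\pm(DS_N)T_\pm^*F=\int_Je^{\pm i(t-t')D}D^{-1}S_NF(t')\,dt'
$$
satisfies the stated bound. Since $5/4<5$, the Christ--Kiselev lemma \cite{CK} allows us to restrict the integral to $t'$ between $s$ and $t$.
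\end{proof}

Let $u$ be a bounded weak solution on $J$. Then $u^5\in L^\infty(J;L^{6/5})$, and the equation holds in the dual of $\dot H^1_0$. We may therefore apply $S_N$ to it, and we obtain a linear equation with source in $L^\infty(J;L^2)$. Uniqueness for that equation yields, for \emph{every} $s\in J$,
\begin{equation}\label{eq:reg}
S_Nu=S_NU(\cdot-s)\vec u(s)-\mu S_N\II_s(u^5).
\end{equation}
If also $u\in Z(J)$, then $u^5\in L^1(J;L^2)$. Letting $N\to\infty$ and using (\ref{eq:duh}), we see that $u$ is then strong.

We recall three facts about strong solutions.
\begin{itemize}
\item[(S1)] They exist locally for all data in $\HH$ and conserve $E$. Two of them with the same data at some time coincide.
\item[(S2)] Given $\phi\in\HH$ and $r>0$, there are $\delta\in(0,r]$ and $\tau>0$ with the following property. If $u$ is strong on $J$, $|J|\le\tau$, and $\|\vec u(s)-\phi\|_\HH\le\delta$ for some $s\in J$, then $\|\vec u(t)-\phi\|_\HH\le r$ for all $t\in J$.
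\item[(S3)] If $\mu=1$, they exist on all of $\R$ \cite{SS94,SS98,BLP}.
\end{itemize}
Fact (S1) is the standard local theory based on (\ref{eq:str}) and (\ref{eq:duh}). For (S2), put $\eta=C\delta+\|U(\cdot)\phi\|_{Z([-\tau,\tau])}$. If $\eta$ is small, a continuity argument gives $\|u\|_{Z(J)}\le2\eta$. By (\ref{eq:duh}),
$$
\|\vec u(t)-\phi\|_\HH\le\delta+\sup_{|t'|\le\tau}\|(U(t')\phi,\partial_tU(t')\phi)-\phi\|_\HH+C\eta^5,
$$
and the right side tends to $0$ with $\delta$ and $\tau$.

\section{Proof of Theorem \ref{th1}}

The theorem rests on two propositions, both valid for either sign of $\mu$.

\begin{proposition}\label{prop1}
There is $c_0>0$ with the following property. Let $u$ be a weak solution on a compact interval $I$ with $|I|\le1$. Let $A\ge1$ and $0<\eta\le c_0A^{-1/3}$, and assume that
$$
\|\vec u(s)\|_\HH\le A,\qquad\|U(\cdot-s)\vec u(s)\|_{Z(I)}\le\eta\qquad\text{for all }s\in I.
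$$
Then $u$ is strong and $\|u\|_{Z(I)}\le2\eta$.
\end{proposition}

\begin{proposition}\label{prop2}
Let $u$ be a weak solution of finite energy on $I$ which is not strong. Then there are an interval $J\subset I$ on which $u$ is strong, and an endpoint $a\in I$ of $J$, such that $u|_J$ has no extension to a strong solution on $J\cup\{a\}$.
\end{proposition}

When $\mu=1$, the conclusion of Proposition \ref{prop2} contradicts (S1) and (S3). So every weak solution of finite energy is strong, and Theorem \ref{th1} follows. It remains to prove the two propositions.

\subsection{Formal argument}

This subsection only explains the idea of Proposition \ref{prop1}. The difference of two bounded solutions solves a linear wave equation with a potential in $L^\infty_t(L^{3/2})$. The proof in \cite{MP} controls this potential on light cones through the flux. We avoid the difference equation, and estimate one solution at a time.

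One would like to use $\|u\|_Z\le\eta+C\|u\|_Z^5$, but $\|u\|_Z$ is not known to be finite, even on a short interval. What is known is that frequencies below $N$ are small in $Z$ on intervals much shorter than $1/N$. Suppose that, for all $N$, they have size at most $X$ on intervals of length $L/N$. On such an interval, the frequencies $M\gg N$ act on the frequencies below $N$ through a source of the form $u_Mu_{\le M}^4$. The energy bound on $u_M$ and Lemma \ref{lem:lin} gain a factor $N/M$. To estimate $u_{\le M}^4$ we must cut the interval into $M/N$ pieces, which loses $(M/N)^{4/5}$. The gain exceeds the loss, so the sum over dyadic $M$ converges, with a constant independent of $L$. A continuity argument can then be run in the parameter $L$.

\subsection{Proof of Proposition \ref{prop1}}

For $L>0$, define
$$
X(L)=\sup\bigl\{\|S_Nu\|_{Z(J)}:\ N>0,\ J\subset I\text{ a compact interval},\ |J|\le L/N\bigr\}.
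$$
The first bound in (\ref{eq:SN}) gives
\begin{equation}\label{eq:start}
X(L)\le CAL^{1/5}.
\end{equation}
In particular $X(L)$ is finite. It is nondecreasing, and cutting an interval into $n$ equal parts shows that
\begin{equation}\label{eq:cut}
X(nL)\le n^{1/5}X(L),\qquad n=1,2,\dots
\end{equation}

Fix $N>0$ and a compact interval $J\subset I$ with $|J|\le L/N$. At every time we have, in $L^{6/5}$,
\begin{equation}\label{eq:tel}
u^5-(S_Nu)^5=\sum_{k\ge0}G_k,\qquad G_k=(S_{2M}u)^5-(S_Mu)^5,\quad M=2^kN .
\end{equation}
Pointwise, $|G_k|\le5|S_{2M}u-S_Mu|\,(|S_{2M}u|^4+|S_Mu|^4)$. Since $\frac9{10}=\frac12+\frac4{10}$, H\"older's inequality and the second bound in (\ref{eq:SN}) give
$$
\|G_k\|_{L^{5/4}(J;L^{10/9})}\le CAM^{-1}\bigl(\|S_{2M}u\|_{Z(J)}^4+\|S_Mu\|_{Z(J)}^4\bigr).
$$
Now $|J|\le2^{k+1}L/(2M)$. So both norms on the right are at most $X(2^{k+1}L)$, which by (\ref{eq:cut}) is at most $2^{(k+1)/5}X(L)$. Summing over $k$, we obtain the key estimate
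\begin{equation}\label{eq:key}
\|u^5-(S_Nu)^5\|_{L^{5/4}(J;L^{10/9})}\le\frac{CA}{N}\sum_{k\ge0}2^{-k}2^{4k/5}X(L)^4\le\frac{CA}{N}X(L)^4 .
\end{equation}

We use (\ref{eq:reg}) with $s$ equal to the left endpoint of $J$. The free term has norm at most $\eta$ in $Z(J)$. We apply (\ref{eq:duh}) to $(S_Nu)^5$, whose norm in $L^1(J;L^2)$ is at most $X(L)^5$. To the rest of $u^5$ we apply Lemma \ref{lem:lin} and (\ref{eq:key}). Taking the supremum over $N$ and $J$, we find
\begin{equation}\label{eq:boot}
X(L)\le\eta+C_1X(L)^5+C_1AX(L)^4\qquad\text{for all }L>0,
\end{equation}
where $C_1$ depends only on $\Omega$.

Choose $c_0$ so that $C_1(4^5c_0^4+4^4c_0^3)\le1$. By (\ref{eq:start}), $X(L)\le2\eta$ for small $L$. Whenever $X(L)\le2\eta$, we have $X(2L)\le4\eta$ by (\ref{eq:cut}), and then (\ref{eq:boot}) gives
$$
X(2L)\le\eta\,\bigl(1+C_14^5\eta^4+C_14^4A\eta^3\bigr)\le2\eta .
$$
Hence $X(L)\le2\eta$ for all $L$. The choice $L=N|I|$ shows that $\|S_Nu\|_{Z(I)}\le2\eta$ for every $N$. By Fatou's lemma $\|u\|_{Z(I)}\le2\eta$, and so $u$ is strong. \qed

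\subsection{Proof of Proposition \ref{prop2}}\label{sec:baire}

To each $\phi\in\HH$ we attach numbers $0<\delta(\phi)\le r(\phi)\le1$ and $0<\tau(\phi)\le1$ such that, on every compact interval of length at most $\tau(\phi)$:
\begin{itemize}
\item[(i)] a weak solution with $\|\vec u(t)-\phi\|_\HH\le r(\phi)$ at all times is strong;
\item[(ii)] a strong solution with $\|\vec u(s)-\phi\|_\HH\le\delta(\phi)$ at one time satisfies $\|\vec u(t)-\phi\|_\HH\le r(\phi)$ at all times.
\end{itemize}
For (i), apply Proposition \ref{prop1} with $A=\|\phi\|_\HH+1$. The free evolutions in its hypothesis have norm at most $Cr+\|U(\cdot)\phi\|_{Z([-\tau,\tau])}$, which is below $c_0A^{-1/3}$ for small $r$ and $\tau$. Then (S2) gives (ii), after decreasing $\tau$. Since $\HH$ is separable, it is covered by countably many of the open balls with centre $\phi$ and radius $\delta(\phi)$. Call their centres $\phi_k$.

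Let $S$ be the set of $t\in I$ having no neighbourhood in $I$ on which $u$ is strong. It is closed in $I$, and nonempty by assumption. We call the components of $I\setminus S$ \emph{gaps}; $u$ is strong on each of them.

Suppose that the conclusion of the proposition fails. Then the restriction of $u$ to any gap extends to a strong solution on the closure of the gap in $I$. This extension equals $u$, because $\vec u$ is continuous in the sense of distributions. Thus
\begin{equation}\label{eq:gap}
u\text{ is strong on the closure in $I$ of every gap.}
\end{equation}
A weak solution which is strong on two intervals sharing an endpoint is strong on their union. It follows that $S$ has no isolated point.

The sets
$$
F_k=\{t\in S:\ \vec u(t)\in\HH,\ \|\vec u(t)-\phi_k\|_\HH\le\delta(\phi_k)\}
$$
are closed in $S$. They cover $S$ up to countably many points, each of which is nowhere dense in $S$. As $S$ is locally compact, Baire's theorem shows that some $F_k$ has an interior point $t_0$ relative to $S$. Choose a compact interval $I'$, which is a neighbourhood of $t_0$ in $I$, with $|I'|\le\tau(\phi_k)$ and $S\cap I'\subset F_k$.

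We claim that $\|\vec u(t)-\phi_k\|_\HH\le r(\phi_k)$ for all $t\in I'$. This is clear if $t\in S$. Otherwise, let $a$ be the point of $S$ closest to $t$ in the segment joining $t$ to $t_0$. Then $a\in F_k$, and $a$ is an endpoint of the gap containing $t$. By (\ref{eq:gap}), $u$ is strong on the segment joining $a$ to $t$, and (ii) proves the claim.

By (i), $u$ is strong on $I'$. This contradicts $t_0\in S$. \qed

\section{Proof of Theorem \ref{th2}}

Part (a) follows from property (i) in Section \ref{sec:baire}, applied near each time $t_0$ with $\phi=\vec u(t_0)$.

For the other parts, let $\Omega=\R^3$ and $\kappa=\|\nabla W\|_2^2=3E(W,0)$. The sharp Sobolev inequality \cite{Ta} reads
\begin{equation}\label{eq:sob}
\|g\|_6^6\le\kappa^{-2}\|\nabla g\|_2^6 .
\end{equation}
We quote two results on blow-up.
\begin{itemize}
\item[(B1)] If a strong solution is bounded in $\HH$ and has a finite maximal time $a$, then there are $t_n\to a$ and $x_n\in\R^3$ such that, for every $R>0$,
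$$
\liminf_{n\to\infty}\int_{B(x_n,R)}|\nabla u(t_n)|^2+\frac12|\partial_tu(t_n)|^2\,dx\ge\kappa .
$$
This is the last corollary in the introduction of Duyckaerts, Kenig and Merle \cite{DKM2}.
\item[(B2)] There exist a strong solution $u$ on some $(0,T]$, an element $\phi\in\HH$, and $\lambda(t)\to0$, such that $\vec u(t)-(\lambda(t)^{-1/2}W(\cdot/\lambda(t)),0)\to\phi$ in $\HH$ as $t\to0$. These are the solutions of \cite{KST}; the convergence in $\HH$ is given by the main theorem of \cite{DKM1}.
\end{itemize}
The strong solutions of these papers are continuous in $\HH$, and ours satisfy all the Strichartz estimates. By (a), the two notions agree.

We shall use the functional
$$
K(\psi)=2\|\nabla\psi_0\|_2^2-6E(\psi)=\|\psi_0\|_6^6-\|\nabla\psi_0\|_2^2-3\|\psi_1\|_2^2 .
$$
If $\psi^n\rightharpoonup\psi$ in $\HH$, the Br\'ezis--Lieb lemma \cite{BL} gives
\begin{equation}\label{eq:bl}
E(\psi^n)=E(\psi)+E(\psi^n-\psi)+o(1),\quad K(\psi^n)=K(\psi)+K(\psi^n-\psi)+o(1).
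\end{equation}

\medskip\noindent\emph{Proof of (c).} The solution in (B2) is bounded, and $\vec u(t)\rightharpoonup\phi$ as $t\to0$. So it is a weak solution on $[0,T]$ with data $\phi$. Its energy is constant on $(0,T]$, and equals $E(\phi)+E(W,0)$ by (\ref{eq:bl}). Decrease $T$ so that the strong solution $v$ with data $\phi$ exists on $[0,T]$. Its energy is $E(\phi)$, so $u\ne v$.

\medskip\noindent\emph{Proof of (b).} If $u=v$ up to time $t_0$, then $\vec u(t_0)=\vec v(t_0)$ has energy $E(\phi)$, and the hypotheses hold again from time $t_0$. It is therefore enough to show that $u$ is strong on some interval $[0,\tau]$.

Put $\psi(t)=\vec u(t)-\phi$ and $h(t)=\|\nabla\psi_0(t)\|_2^2$. By (\ref{eq:thr}), weak continuity and (\ref{eq:bl}), there are $\gamma,\tau>0$ such that
\begin{equation}\label{eq:Epsi}
E(\psi(t))\le\kappa/3-\gamma\qquad\text{for a.e. }t\in[0,\tau].
\end{equation}

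We first show that $h\le\kappa$ on $[0,\tau]$, by a variant of Levine's concavity argument \cite{Le}. Suppose that $h(t_1)>\kappa$. Since $h$ is lower semicontinuous and $h(0)=0$, there is a last time $a<t_1$ at which $h(a)\le\kappa$. By (\ref{eq:sob}), $K(\psi(a))\le0$. By (\ref{eq:Epsi}), $K(\psi(t))\ge6\gamma$ for a.e.\ $t\in(a,t_1)$.

Let $z=u-U(\cdot-a)\vec u(a)$, so that $\Box z=u^5$ and $\vec z(a)=0$. Below, $o(1)$ refers to the limit $t\downarrow a$. We have $\vec z(t)=\psi(t)-\psi(a)+o(1)$ in $\HH$, and therefore, by (\ref{eq:bl}),
$$
K(\vec z(t))\ge6\gamma+o(1)\qquad\text{for a.e. }t\in(a,t_1).
$$
Next, $z(t)$ is bounded in $L^6$ and tends to $0$ in $L^2$. Hence $|z|\rightharpoonup0$ in $L^6$ and $|z|^5\rightharpoonup0$ in $L^{6/5}$. Since $u-z$ converges strongly in $L^6$, and
$$
|u^5-z^5|\,|z|\le C\bigl(|u-z|\,|z|^5+|u-z|^5|z|\bigr),
$$
we get $\int u^5z\,dx=\|z\|_6^6+o(1)$.

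On $(a,t_1)$, the functions $z$, $\partial_tz$, $\partial_t^2z$ are bounded in $H^1$, $L^2$, $H^{-1}$ respectively. Thus $y=\|z\|_2^2$ belongs to $W^{2,\infty}$, with $y(a)=y'(a)=0$, and almost everywhere
$$
\tfrac12y''=\|\partial_tz\|_2^2-\|\nabla z\|_2^2+\int u^5z\,dx=4\|\partial_tz\|_2^2+K(\vec z)+o(1).
$$
So $y''\ge8\|\partial_tz\|_2^2+\gamma$ a.e.\ on some interval $(a,b)$. There $y>0$, and $yy''\ge2(y')^2$ because $(y')^2\le4y\|\partial_tz\|_2^2$. This means that $1/y$ is concave on $(a,b)$. A concave function cannot tend to $+\infty$ at a finite endpoint, so we have a contradiction. Hence $h\le\kappa$ on $[0,\tau]$.

Now (\ref{eq:sob}) gives $\|\psi_0(t)\|_6^6\le h(t)$, and (\ref{eq:Epsi}) becomes
$$
\|\nabla\psi_0(t)\|_2^2+\tfrac32\|\psi_1(t)\|_2^2\le\kappa-3\gamma .
$$
By lower semicontinuity this holds for every $t\in[0,\tau]$. The norm of $(\nabla\phi_0,\phi_1)$ in $L^2(B(x,R))$ tends to $0$ with $R$, uniformly in $x$. So, for some $R>0$,
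$$
\sup_{0\le t\le\tau}\ \sup_{x\in\R^3}\int_{B(x,R)}|\nabla u(t)|^2+\tfrac12|\partial_tu(t)|^2\le\kappa-\gamma .
$$
By (B1) and time reversal, the conclusion of Proposition \ref{prop2} cannot hold on $[0,\tau]$. Thus $u$ is strong there. \qed

\section{Local solutions and higher dimensions}

\subsection{Proof of Theorem \ref{th3}}

Write $e(u)=\frac12|\partial_tu|^2+\frac12|\nabla u|^2+\frac16u^6$. We use two standard forms of finite speed of propagation, both valid in either time direction \cite{SS98}. First, a strong solution $v$ on $\R^3$ satisfies
\begin{equation}\label{eq:cone}
\int_{B(x_0,R)}e(v(t))\,dx\le\int_{B(x_0,R+|t-s|)}e(v(s))\,dx .
\end{equation}
Second, consider two solutions $u,v$ which have bounded energy and belong to $L^5_t(L^{10}_x)$ in a truncated light cone $\Gamma$. If their data agree on the base $\{t=s\}$, then they agree in $\Gamma$. Indeed $u-v=-\II_s(1_\Gamma(u^5-v^5))$ in $\Gamma$, and we can apply (\ref{eq:duh}) on short time intervals. We refer to this as \emph{uniqueness in cones}.

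\begin{lemma}\label{lem:loc}
There is $\varepsilon_0>0$ with the following property. Let $u$ be as in Theorem \ref{th3}, let $[t_0-\tau,t_0+\tau]\times\overline B(x_0,4\tau)\subset O$, and assume that $\int_{B(x_0,4\tau)}e(u(t))\,dx\le\varepsilon_0$ for $|t-t_0|\le\tau$. Then $u$ belongs to $L^5_t(L^{10}_x)$ near $(t_0,x_0)$.
\end{lemma}

\begin{proof}
By translation and scaling we may take $(t_0,x_0)=0$ and $\tau=1$. Let $w=\chi u$, where $\chi\in C_0^\infty(B(0,4))$ equals $1$ on $B(0,3)$. Then $\|\vec w(t)\|_\HH\le\varepsilon$ for $|t|\le1$, where $\varepsilon\to0$ with $\varepsilon_0$.

In this proof $S_N$ denotes convolution with $N^3\rho(Nx)$, where $\rho\in C_0^\infty(B(0,1))$ is even and nonnegative, with integral $1$. The bounds (\ref{eq:SN}) and Lemma \ref{lem:lin} remain true. Put
$$
\Gamma_N=\{(t,x):\ |t|\le1,\ |x|<2-t-2/N\}.
$$
These sets increase with $N$, and $\Box S_Nw=-S_N(1_{\Gamma_{2N}}w^5)$ in $\Gamma_N$. By finite speed of propagation, in $\Gamma_N\cap\{t\ge s\}$ we have
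$$
S_Nw=S_NU(\cdot-s)\vec w(s)-S_N\II_s(1_{\Gamma_{2N}}w^5).
$$
Define $X(L)$ as the supremum of $\|1_{\Gamma_N}S_Nw\|_{Z(J)}$ over $N>0$ and $J\subset[-1,1]$ with $|J|\le L/N$. Then (\ref{eq:start}), with $A=\varepsilon$, and (\ref{eq:cut}) hold as before.

Write $w^5=(S_{2N}w)^5+\sum_{k\ge1}G_k$, with $G_k$ as in (\ref{eq:tel}) for $w$. On $\Gamma_{2N}$ the first term has norm at most $X(2L)^5\le2X(L)^5$ in $L^1(J;L^2)$. For $M=2^kN$ with $k\ge1$ we have $\Gamma_{2N}\subset\Gamma_M\subset\Gamma_{2M}$. So the proof of (\ref{eq:key}) applies to $1_{\Gamma_{2N}}\sum_{k\ge1}G_k$. We obtain
$$
X(L)\le C\bigl(\varepsilon+X(L)^5+\varepsilon X(L)^4\bigr).
$$
For small $\varepsilon$, the doubling argument gives $X(L)\le2C\varepsilon$ for all $L$. By Fatou's lemma, $w$ is in $L^5_t(L^{10}_x)$ on $\{|t|<1,\ |x|<2-t\}$.
\end{proof}

Let $\Sigma$ be the set of points of $O$ near which $u$ is not in $L^5_t(L^{10}_x)$. It is closed in $O$. Suppose that it is not empty. After shrinking $O$, we may assume that $O=J\times B$, and that $\vec u$ is bounded and weakly continuous in $\HH(B)=H^1(B)\times L^2(B)$.

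Cover $\HH(B)$ by countably many closed balls of radius $\delta$. Their preimages under $(t,x)\mapsto\vec u(t)$ are closed and cover $\Sigma$. Baire's theorem gives a point $(t_0,x_0)\in\Sigma$ and a centre $\phi$ such that $\|\vec u(t)-\phi\|_{\HH(B)}\le\delta$ for all $(t,x)\in\Sigma$ near $(t_0,x_0)$. Let
$$
Q=[t_0-\tau,t_0+\tau]\times\overline B(x_0,7\tau),
$$
and let $S$ be the projection of the compact set $\Sigma\cap Q$ on the time axis. If $\delta$ is small, depending only on $B$, and $\tau$ is then small, we have $Q\subset O$ and
$$
\int_{B(x_0,7\tau)}e(u(a))\,dx\le\varepsilon_0\qquad\text{for all }a\in S .
$$

Let $|t-t_0|\le\tau$ with $t\notin S$, and let $a$ be the point of $S$ closest to $t$ in the segment joining $t$ to $t_0$. By (S3) there is a global strong solution $v$ with $\vec v(t)=\vec u(t)$ on $B(x_0,6\tau)$. Uniqueness in cones shows that $u=v$ on $B(x_0,5\tau)$ at all times strictly between $t$ and $a$. By weak continuity, $\vec u(a)=\vec v(a)$ on that ball. Now (\ref{eq:cone}) gives $\int_{B(x_0,4\tau)}e(u(t))\,dx\le\varepsilon_0$.

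This bound thus holds for all $|t-t_0|\le\tau$, and Lemma \ref{lem:loc} contradicts $(t_0,x_0)\in\Sigma$. Hence $\Sigma$ is empty, which is the first assertion.

For the second, let $u_1,u_2$ be two solutions with the same data, and fix $t\in(0,T)$ and $R>0$. Let $v_j$ be global strong solutions with $\vec v_j(t)=\vec u_j(t)$ on $B(0,R+2t)$. As above, $\vec v_j(0)=\vec u_j(0)$ on $B(0,R+t)$. Uniqueness in cones gives $v_1(t)=v_2(t)$ on $B(0,R)$. So $u_1(t)=u_2(t)$ there. \qed

\subsection{Proof of Theorem \ref{th4}}

Let $f(u)=|u|^{p-1}u$ and $\HH=\dot H^1\times L^2(\R^d)$, and let $S_N$ be the heat operator again. We take
$$
q=\frac{2(d+1)}{d-2},\quad\frac1r=\frac12-\frac{d-2}{d^2-1},\quad
\frac1m=\frac12+\frac d{d^2-1},\quad\sigma=\frac d{2(d-1)},
$$
and we now set $Z(J)=L^q(J;\dot B^\sigma_{r,2})$ and $Z'(J)=L^{q/p}(J;\dot B^\sigma_{m,2})$. A solution is called strong if $\vec u\in C(I;\HH)$ and $u\in Z(J)$ for compact $J\subset I$.

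The pairs $(q,r)$ and $((q/p)',m')$ are sharp wave-admissible. The Strichartz estimates \cite{GV95}, in the form recalled in \cite[Section 2]{B+}, give (\ref{eq:str}), and (\ref{eq:duh}) with $Z'(J)$ in place of $L^1(J;L^2)$. Shifting the regularity by $\sigma$, and using $m\le2\le r$, they also give
\begin{equation}\label{eq:low}
\|\II_sF\|_{L^q(J;L^r)}\le C\|F\|_{L^{q/p}(J;L^m)} .
\end{equation}
We have $\frac1m=\frac1r+\frac{p-1}q$ and $\dot H^{1+1/q}\subset\dot B^\sigma_{r,2}\subset L^q$. By H\"older's inequality,
\begin{equation}\label{eq:diff}
\|f(g)-f(\tilde g)\|_m\le C\|g-\tilde g\|_r\,\bigl(\|g\|_{\dot B^\sigma_{r,2}}+\|\tilde g\|_{\dot B^\sigma_{r,2}}\bigr)^{p-1}.
\end{equation}
Since $0<\sigma<1$, we may apply this to translates of $g$ and use the description of Besov norms by differences. We get $\|f(u)\|_{Z'(J)}\le C\|u\|_{Z(J)}^p$, and (S2) follows as before. The difference of two strong solutions with the same data lies in $L^\infty(J;H^1)\subset L^q(J;L^r)$. So (\ref{eq:low}) and (\ref{eq:diff}) give uniqueness of strong solutions.

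We now prove Proposition \ref{prop1} in this setting. The following bounds are immediate from the Littlewood--Paley decomposition:
\begin{gather*}
\|S_Ng\|_{\dot B^\sigma_{r,2}}\le CN^{1/q}\|\nabla g\|_2,\qquad
\|S_NG\|_{\dot B^\sigma_{m,2}}\le CN^\sigma\|G\|_m,\\
\|S_{2M}g-S_Mg\|_r\le CM^{-\sigma}\|S_{2M}g\|_{\dot B^\sigma_{r,2}} .
\end{gather*}
For the last one, write $S_{2M}-S_M=(1-e^{3\Delta/(4M^2)})S_{2M}$. With $X(L)$ defined as before, (\ref{eq:start}) and (\ref{eq:cut}) hold with the exponent $1/q$ instead of $1/5$. For $|J|\le L/N$, $M=2^kN$ and $G_k=f(S_{2M}u)-f(S_Mu)$, estimate (\ref{eq:diff}) gives
$$
\|S_NG_k\|_{Z'(J)}\le C(N/M)^\sigma X(2^{k+1}L)^p\le C2^{-k(\sigma-p/q)}X(L)^p .
$$
These bounds are summable, because
$$
\sigma-\frac pq=\frac1{d^2-1}>0 .
$$
Thus (\ref{eq:boot}) is replaced by $X(L)\le\eta+CX(L)^p$. As $p>1$, the doubling argument closes for small $\eta$, and we conclude as before that $u$ is strong.

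Properties (i) and (ii) of Section \ref{sec:baire} follow, and the proof of Proposition \ref{prop2} uses nothing else about the equation. Finally, for all data in $\HH$ there is a global solution with $\vec u\in C(\R;\HH)$ \cite{SS94,SS98}. It is strong by (i). So (S3) holds, and Theorem \ref{th4} follows in the same way as Theorem \ref{th1}. \qed

\end{document}
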